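\documentclass{amsart}
\usepackage{amsmath, amssymb, amsfonts}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Real}{Re}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Vad}{\mathcal V_{ad}}
\newcommand{\Vrad}{\mathcal V_{rad}}

\begin{document}

\allowdisplaybreaks

\title[Transmission Eigenvalues for Sign-Changing Media]{Failure of Existence and Discreteness of Transmission Eigenvalues for Sign-Changing Acoustic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
This paper investigates the interior transmission eigenvalue problem for an isotropic acoustic medium whose contrast may change sign up to the boundary. We show that both the existence and the discreteness of the eigenvalues can fail in this situation. As the square slowness enters only the mass term, its weak convergence entails strong convergence of the states, and this makes the Baire category theorem applicable. On every bounded Lipschitz domain, a generic two-phase medium is shown to have no transmission eigenvalue, real or complex. The same holds for a generic continuous contrast that changes sign on the boundary. On the ball, a generic radial medium, two-phase or smooth, has transmission eigenvalues that are dense in the complex plane and non-scattering wave numbers that are dense in the positive axis. Finally, we construct a planar Lipschitz domain and a continuous contrast, vanishing only on one arc, for which every nonzero complex number is a transmission eigenvalue.
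\end{abstract}

\maketitle

\section{Introduction}

This paper determines how the spectrum of the acoustic interior transmission problem can behave when no sign is imposed on the contrast. The problem reads
\begin{equation}\label{itp}
	\left\{\begin{aligned}
		&\Delta u + k^2\nu u = 0 &&\text{in }\Omega\\
		&\Delta v + k^2 v = 0 &&\text{in }\Omega\\
		&u-v\in H^2_0(\Omega).
	\end{aligned}\right.
\end{equation}
Here, $\Omega\subset\mathbb R^N$ ($N\geq2$) is a bounded Lipschitz domain, $\nu\colon\Omega\to\mathbb R$ is the square slowness (refractive index), and $\nu-1$ is the contrast; see Assumption~\ref{assumption} for the precise setting. A number $k\in\mathbb C\setminus\{0\}$ is a \emph{transmission eigenvalue} if \eqref{itp} has a nontrivial solution $(u,v)\in L^2(\Omega)\times L^2(\Omega)$. We write $\sigma(\nu)$ for the set of these numbers. The problem goes back to Kirsch \cite{kirsch86} and Colton and Monk \cite{colton88}. Every wave number at which some incident wave is not scattered belongs to $\sigma(\nu)$, and sampling methods in inverse scattering have to avoid this set \cite{cch22}.

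If the contrast has one sign and stays away from zero, then $\sigma(\nu)$ is discrete \cite{ckp89,rynne91} and contains infinitely many real points \cite{ps08,cgh10}. Sylvester \cite{sylvester12} showed that discreteness requires this condition only near $\partial\Omega$; see \cite{nguyen17} for further extensions. With a nonvanishing contrast on $\partial\Omega$ and additional regularity, existence was obtained in \cite{robbiano13,lv13}. Whether the sign condition can be dropped is a long-standing question, for which we refer to the surveys \cite{ch13,cch21}. It has two parts:
\begin{enumerate}
	\item[(Q1)] Does every medium with $\supp(\nu-1)=\overline\Omega$ have a transmission eigenvalue?
	\item[(Q2)] Is $\sigma(\nu)$ discrete for every such medium?
\end{enumerate}
To the best of our knowledge, both have remained open. Failures of discreteness or of the Fredholm property are known when there is a contrast in the principal part \cite{lv12,bc13}, which is absent from \eqref{itp}. Media that scatter every incident wave are also known \cite{gh12,bps14}, but this property does not exclude transmission eigenvalues on the support of the contrast.

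Our starting point is an idea from the numerical analysis of full waveform inversion by Ammann and Yousept \cite[Theorem 5.2]{ay24}. They exploit that $\nu$ appears only in the mass term. The states therefore obey estimates that depend on nothing but the pointwise bounds of $\nu$, and weak convergence of $\nu$ gives strong convergence of the states. We transfer this principle to \eqref{itp} (see Lemmata~\ref{lemma weak} and~\ref{lemma radial}). It makes suitable spectral properties open or closed in the weak topology, in which boundary layers are negligible. The Baire category theorem can then be used, in the spirit of \cite{simon95}.

In this way, (Q1) is answered in the negative on every domain (see Theorem~\ref{theorem empty}), and (Q2) is answered in the negative in every dimension (see Theorem~\ref{theorem dense}). In both cases the contrast can be chosen to take just two nonzero values. The last section goes further for $N=2$ and exhibits a medium with $\sigma(\nu)=\mathbb C\setminus\{0\}$ (see Theorem~\ref{theorem plane}). That result rests on a different argument, which combines a hidden reflection symmetry with a nonzero Fredholm index.

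\section{Preliminaries}

This section fixes the setting and provides two lemmata on weak convergence. Solutions are complex-valued, and coefficients are real-valued.

\begin{assumption}\label{assumption}
	The set $\Omega\subset\mathbb R^N$, $N\geq2$, is a bounded connected Lipschitz domain, and the numbers $\nu_-,\nu_+$ satisfy $0<\nu_-<1<\nu_+$.
\end{assumption}

The admissible set
\begin{equation*}
	\Vad\coloneqq\{\nu\in L^2(\Omega):\nu_-\leq\nu\leq\nu_+\text{ a.e. in }\Omega\}
\end{equation*}
always carries the weak topology of $L^2(\Omega)$, in which it is compact and metrizable. If $\Omega$ is a ball, $\Vrad$ denotes the closed subset of radial functions. A medium is called \emph{two-phase} if $\nu\in\{\nu_-,\nu_+\}$ almost everywhere. A property is \emph{generic} in a completely metrizable space if it holds on a countable intersection of dense open sets. By the Baire category theorem, it then holds on a dense set.

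We recall that $\|\Delta\cdot\|_{L^2}$ is an equivalent norm on $H^2_0$ of a bounded domain or a strip. Moreover, $v\neq0$ for every nontrivial solution to \eqref{itp}. Otherwise, the zero extension of $u$ would be a compactly supported $H^2(\mathbb R^N)$-function with $|\Delta u|\leq C|u|$, and such a function vanishes by unique continuation \cite[Theorem 17.2.6]{hormander85}.

The first lemma is the time-harmonic counterpart of \cite[Theorem 5.2]{ay24}.

\begin{lemma}\label{lemma weak}
	Let Assumption~\ref{assumption} hold. Let $\nu_i\rightharpoonup\nu$ in $\Vad$, $k_i\to k$ in $\mathbb C$, and $u_i\rightharpoonup u$ in $L^2(\Omega)$, where $\Delta u_i+k_i^2\nu_iu_i=0$ in $\Omega$. Then $u_i\to u$ in $L^2_{loc}(\Omega)$ and $\Delta u+k^2\nu u=0$ in $\Omega$.
\end{lemma}

\begin{proof}
	The sequence $\{\Delta u_i\}$ is bounded in $L^2(\Omega)$. By interior regularity, $\{u_i\}$ is bounded in $H^2_{loc}(\Omega)$, and Rellich's theorem gives the strong convergence. For $\phi\in C_0^\infty(\Omega)$, it follows that
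	\begin{equation*}
		\int_\Omega(\nu_iu_i-\nu u)\phi\dd x=\int_\Omega\nu_i(u_i-u)\phi\dd x+\int_\Omega(\nu_i-\nu)u\phi\dd x\to0.
	\end{equation*}
	Hence, the equation passes to the limit.
\end{proof}

\begin{lemma}\label{lemma two phase}
	Let Assumption~\ref{assumption} hold. A generic element of $\Vad$ is two-phase. If $\Omega$ is a ball, the same is true in $\Vrad$.
\end{lemma}

\begin{proof}
	The functional $I(\nu)\coloneqq\int_\Omega(\nu_+-\nu)(\nu-\nu_-)\dd x\geq0$ is concave and continuous on $L^2(\Omega)$, and thus weakly upper semicontinuous. The two-phase media therefore form the intersection of the open sets $\{I<1/j\}$, $j\in\mathbb N$. To see that they are dense, partition $\Omega$ by small cubes (resp.\ thin concentric shells). On each cell, replace $\nu$ by a two-phase (resp.\ radial two-phase) function with the same mean. These functions converge weakly to $\nu$ as the partition is refined.
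\end{proof}

\section{Radial Media with Dense Spectrum}\label{section radial}

In this section, $\Omega$ is the ball of radius $R$ centered at the origin. As in \cite{colton88}, we separate variables. For $\nu\in\Vrad$, $z\in\mathbb C$, and $n=2\ell+N$ with $\ell\in\mathbb N_0$, let $a=a_n(\cdot\,;z,\nu)\in C([0,R])$ solve
\begin{equation}\label{volterra}
	a(r)=1-z\int_0^rs^{1-n}\int_0^s\nu(t)a(t)t^{n-1}\dd t\dd s.
\end{equation}
For $\nu\equiv1$, the double integral maps $t^{2j}$ to $r^{2j+2}/((2j+2)(2j+n))$. Hence, Picard iteration yields a unique solution, which is entire in $z$ and satisfies
\begin{equation}\label{bound a}
	|a(r)-1|\leq\exp\left(\frac{|z|\nu_+r^2}{2n}\right)-1,\qquad|a'(r)|\leq\frac{|z|\nu_+r}{n}\|a\|_{C([0,R])}.
\end{equation}
We abbreviate $a^0\coloneqq a_n(\cdot\,;z,1)$. Since $(r^{n-1}a')'=-z\nu r^{n-1}a$, it holds that
\begin{equation}\label{wronskian}
	r^{n-1}\big(a(a^0)'-a'a^0\big)(r)=z\int_0^r(\nu-1)aa^0t^{n-1}\dd t.
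\end{equation}
This motivates the definition
\begin{equation*}
	D_n(z,\nu)\coloneqq\int_0^R(\nu-1)aa^0r^{n-1}\dd r.
\end{equation*}
The function $D_n(\cdot,\nu)$ is entire and real on the real axis.

\begin{lemma}\label{lemma radial}
	Let $\nu\in\Vrad$ and $k\in\mathbb C\setminus\{0\}$.
	\begin{enumerate}
		\item[(i)] It holds that $k\in\sigma(\nu)$ if and only if $D_n(k^2,\nu)=0$ for some $n\in N+2\mathbb N_0$.
		\item[(ii)] If $\nu_i\rightharpoonup\nu$ in $\Vrad$, then $D_n(\cdot,\nu_i)\to D_n(\cdot,\nu)$ locally uniformly in $\mathbb C$.
		\item[(iii)] If $\nu\geq1$, $\nu\not\equiv1$, and $|k|^2\nu_+R^2\leq1$, then $k\notin\sigma(\nu)$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	(i) Let $z=k^2$, and let $Q\neq0$ be a homogeneous harmonic polynomial of degree $\ell$. Then $a(|x|)Q(x)$ and $a^0(|x|)Q(x)$ belong to $H^2(\Omega)$ and solve the first and the second equation in \eqref{itp}, respectively. The Cauchy data of $a$ and $a^0$ at $r=R$ are nonzero. By \eqref{wronskian}, they are parallel if and only if $D_n(z,\nu)=0$. In that case, suitable multiples of the two functions solve \eqref{itp}.

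	Conversely, let $(u,v)$ be a nontrivial solution to \eqref{itp}. Choose a spherical harmonic, of degree $\ell$ say, along which $v$ has a nonzero component. By elliptic regularity, $u$ and $v$ are locally bounded. Their components are therefore multiples of $r^\ell a$ and $r^\ell a^0$, because the other solutions to the radial equations are unbounded at $r=0$. These components have the same Cauchy data at $r=R$, so that $D_n(z,\nu)=0$.

	(ii) Let $z_i\to z$. By \eqref{bound a} and the Arzel\`a--Ascoli theorem, every subsequence of $\{a_n(\cdot\,;z_i,\nu_i)\}$ has a uniformly convergent subsequence. The profiles $\nu_i$ converge weakly-* in $L^\infty(0,R)$. Thus, we can pass to the limit in \eqref{volterra}, and the limit is $a_n(\cdot\,;z,\nu)$ by uniqueness. It follows that $D_n(z_i,\nu_i)\to D_n(z,\nu)$.

	(iii) Since $n\geq2$, \eqref{bound a} gives $|aa^0-1|\leq e^{1/2}-1<1$. Hence, $\Real D_n(k^2,\nu)>0$ for every $n$.
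\end{proof}

Part (iii) is a radial version, for complex $k$, of the Faber--Krahn inequality in \cite{cps07}. From now on, let $R=1$. We show that a small perturbation near the boundary can give $D_n$ an essentially arbitrary shape.

\begin{lemma}\label{lemma polynomial}
	Let $0<r_0<r_1<r_2<1$, let $\nu\in\Vrad$ satisfy $\nu=1$ for $|x|>r_0$, and let $P$ be a real polynomial. Then there exist radial functions $\mu_n\in C_0^\infty(\{r_2<|x|<1\})$ such that, as $n\to\infty$,
	\begin{equation*}
		\mu_n\to0\quad\text{in }C^\infty(\mathbb R^N),\qquad r_1^{-n}D_n(\cdot,\nu+\mu_n)\to P\quad\text{locally uniformly in }\mathbb C.
	\end{equation*}
\end{lemma}

\begin{proof}
	By \eqref{volterra}, we have that
	\begin{equation*}
		a^0(r)=\sum_{j\geq0}(-zr^2)^j\prod_{i=0}^{j-1}\frac1{(2i+2)(2i+n)}.
	\end{equation*}
	No cancellation occurs among the coefficients when this series is squared. Hence,
	\begin{equation}\label{coefficients}
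		a^0(r)^2=\sum_{j\geq0}g_{n,j}z^jr^{2j},\qquad c_jn^{-j}\leq|g_{n,j}|\leq\frac{n^{-j}}{j!},
	\end{equation}
	with constants $c_j>0$ independent of $n$. Write $P(z)=\sum_{j=0}^MP_jz^j$. Choose real functions $\phi_0,\dots,\phi_M\in C_0^\infty((r_2,1))$ with $\int_0^1\phi_jr^{2i}\dd r=\delta_{ij}$ for $0\leq i,j\leq M$, and set
	\begin{equation*}
		\psi_n\coloneqq\sum_{j=0}^M\frac{P_j}{g_{n,j}}\phi_j,\qquad\mu_n(r)\coloneqq r_1^nr^{1-n}\psi_n(r).
	\end{equation*}
	Then $|\psi_n|\leq Cn^M$ and $\|\mu_n\|_{C^s}\leq C_sn^{M+s}(r_1/r_2)^n\to0$ for every $s$. In particular, $\nu+\mu_n\in\Vrad$ for large $n$.

	All estimates below are uniform for $z$ in a bounded set. By \eqref{coefficients},
	\begin{equation}\label{linear term}
		\int_0^1\psi_n(a^0)^2\dd r=P(z)+\sum_{j>M}g_{n,j}z^j\int_0^1\psi_nr^{2j}\dd r=P(z)+O(n^{-1}).
	\end{equation}
	Let $a\coloneqq a_n(\cdot\,;z,\nu+\mu_n)$. Due to \eqref{bound a}, both $a$ and $a^0$ equal $1+O(n^{-1})$. The right-hand side of \eqref{wronskian} for $\nu+\mu_n$ is $O(r_0^n+n^Mr_1^n)$. Therefore, $(a/a^0)'=O(n^M(r_1/r_2)^n)$ on $[r_2,1]$, and on this interval
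	\begin{equation*}
		a=\big(\theta_n+O(n^M(r_1/r_2)^n)\big)a^0,\qquad\theta_n\coloneqq\frac{a(r_2)}{a^0(r_2)}=1+O(n^{-1}).
	\end{equation*}
	We conclude that
	\begin{equation*}
		r_1^{-n}D_n(z,\nu+\mu_n)=O\big((r_0/r_1)^n\big)+\theta_n\int_0^1\psi_n(a^0)^2\dd r+O\big(n^{2M}(r_1/r_2)^n\big),
	\end{equation*}
	and the claim follows from \eqref{linear term}.
\end{proof}

Let $\Vrad^\infty$ be the set of all radial $\nu\in C^\infty(\mathbb R^N)$ with $\nu_-\leq\nu\leq\nu_+$ and $\nu=1$ outside $\Omega$. It is completely metrizable in the $C^\infty$-topology.

\begin{theorem}\label{theorem dense}
	Let Assumption~\ref{assumption} hold with $\Omega$ the unit ball. For a generic $\nu\in\Vrad$, and for a generic $\nu\in\Vrad^\infty$, it holds that $\supp(\nu-1)=\overline\Omega$ and
	\begin{equation*}
		\sigma(\nu)\text{ is dense in }\mathbb C,\qquad\sigma(\nu)\cap(0,\infty)\text{ is dense in }(0,\infty).
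	\end{equation*}
	In the first case, $\nu$ is in addition two-phase.
\end{theorem}

\begin{proof}
	For an open disc $O\subset\mathbb C\setminus\{0\}$, let $\mathcal G_O$ be the set of all $\nu$ such that some $D_n(\cdot,\nu)$ has a zero in $O$ and is not identically zero. For an open interval $J\subset(0,\infty)$, let $\mathcal G_J$ be the set of all $\nu$ such that some $D_n(\cdot,\nu)$ takes both signs on $J$. By Lemma~\ref{lemma radial}(ii) and Hurwitz's theorem, these sets are open in $\Vrad$, and hence also in $\Vrad^\infty$.

	They are dense in both spaces. Indeed, extend $\nu$ by $1$ outside $\Omega$. The dilations $\nu(\cdot/r_0)$ converge to $\nu$ as $r_0\uparrow1$, so we may assume that $\nu=1$ for $|x|>r_0$. Apply Lemma~\ref{lemma polynomial} with $P(z)=(z-z_0)(z-\overline{z_0})$ for some $z_0\in O$, or with $P(z)=z-z_0$ for some $z_0\in J$. For large $n$, this gives $\nu+\mu_n\in\mathcal G_O$ by Hurwitz's theorem, or $\nu+\mu_n\in\mathcal G_J$, respectively.

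	Now let $O$ and $J$ run through the discs and intervals with rational data. Lemma~\ref{lemma radial}(i) and $\sigma(\nu)=-\sigma(\nu)$ yield both density statements. In $\Vrad$, the remaining claims follow from Lemma~\ref{lemma two phase}. In $\Vrad^\infty$, the media that equal $1$ on a fixed ball in $\Omega$ form a closed set without interior points, which gives the claim on the support.
\end{proof}

\begin{remark}
	For $k>0$, the function $a^0(|x|)Q(x)$ is a Herglotz wave. The real eigenvalues in Theorem~\ref{theorem dense} are therefore non-scattering wave numbers. In particular, there are smooth media, arbitrarily close to the homogeneous one, whose far-field operator fails to be injective on a dense set of wave numbers.
\end{remark}

\section{Media with Empty Spectrum}

We return to a general domain. Besides $\Vad$, we consider
\begin{equation*}
	\mathcal V_c\coloneqq\{\nu\in C(\overline\Omega):\nu_-\leq\nu\leq\nu_+\text{ and }\nu(x_0)=1\text{ for some }x_0\in\partial\Omega\},
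\end{equation*}
which is closed in the uniform norm. The media whose contrast takes both signs on a connected component of $\partial\Omega$ form a nonempty open subset of $\mathcal V_c$. The next lemma isolates a radial inclusion by analytic continuation; compare the examples in \cite{gh12}.

\begin{lemma}\label{lemma inclusion}
	Let Assumption~\ref{assumption} hold. Let $B$ be a ball centered at a point of $\partial\Omega$, and let $B'$ be a ball of radius $R$ with $\overline{B'}\subset B\cap\Omega$. Suppose that $\nu\in\Vad$ equals $1+\mu$ in $B\cap\Omega$, where $\mu\geq0$ is not identically zero, vanishes outside $B'$, and is radial about the center of $B'$. Then $\sigma(\nu)$ contains no $k$ with $|k|^2\nu_+R^2\leq1$.
\end{lemma}

\begin{proof}
	Let $(u,v)$ be a nontrivial solution to \eqref{itp}, and let $w\in H^2(\mathbb R^N)$ be the zero extension of $u-v$. Then $\Delta w+k^2w$ is the zero extension of $-k^2(\nu-1)u$. Hence, $w$ is analytic in the connected set $B\setminus\overline{B'}$. As $w$ vanishes on the nonempty open set $B\setminus\overline\Omega$, it vanishes in $B\setminus\overline{B'}$. Thus, $w\in H^2_0(B')$, and $(u,v)$ solves \eqref{itp} in $B'$. This solution is nontrivial, since $v\neq0$ is analytic in $\Omega$. The claim follows from Lemma~\ref{lemma radial}(iii).
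\end{proof}

\begin{theorem}\label{theorem empty}
	Let Assumption~\ref{assumption} hold.
	\begin{enumerate}
		\item[(i)] A generic $\nu\in\Vad$ is two-phase and satisfies $\sigma(\nu)=\emptyset$.
		\item[(ii)] A generic $\nu\in\mathcal V_c$ satisfies $\supp(\nu-1)=\overline\Omega$ and $\sigma(\nu)=\emptyset$.
	\end{enumerate}
\end{theorem}

\begin{proof}
	Fix a ball $B_0$ with $\overline{B_0}\subset\Omega$. For $j\in\mathbb N$, let $\mathcal C_j$ be the set of all $\nu\in\Vad$ for which \eqref{itp} has a solution with
	\begin{equation}\label{normalization}
		j^{-1}\leq|k|\leq j,\qquad\|u\|_{L^2(\Omega)}+\|v\|_{L^2(\Omega)}\leq j,\qquad\|v\|_{L^2(B_0)}=1.
	\end{equation}
	A nonzero analytic function $v$ cannot vanish on $B_0$. Therefore, $\sigma(\nu)\neq\emptyset$ if and only if $\nu\in\bigcup_j\mathcal C_j$.

	We first show that $\mathcal C_j$ is weakly closed. Let $\nu_i\in\mathcal C_j$ converge weakly to $\nu$, and let $(k_i,u_i,v_i)$ be associated solutions. Along a subsequence, $k_i\to k$ and $(u_i,v_i)\rightharpoonup(u,v)$ in $L^2(\Omega)\times L^2(\Omega)$. By Lemma~\ref{lemma weak}, the limit satisfies both differential equations and $v_i\to v$ in $L^2(B_0)$. Hence, \eqref{normalization} is preserved. Moreover, $\Delta(u_i-v_i)=-k_i^2(\nu_iu_i-v_i)$ is bounded in $L^2(\Omega)$. Thus, $\{u_i-v_i\}$ is bounded in $H^2_0(\Omega)$, and $u-v\in H^2_0(\Omega)$. This proves $\nu\in\mathcal C_j$. In particular, $\mathcal C_j\cap\mathcal V_c$ is closed in $\mathcal V_c$.

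	Next, we show that $\mathcal C_j$ has no interior points. Let $\nu$ be given and $x_0\in\partial\Omega$, with $\nu(x_0)=1$ in case (ii). For $\delta>0$, take a continuous function $0\leq\chi_\delta\leq1$ that equals $1$ on $B(x_0,\delta)$ and vanishes outside $B(x_0,2\delta)$. Take also a continuous function $\mu_\delta$ as in Lemma~\ref{lemma inclusion}, with $B=B(x_0,\delta)$, $j^2\nu_+R^2\leq1$, and $\mu_\delta\leq\min\{\delta,\nu_+-1\}$. Then
	\begin{equation*}
		\nu_\delta\coloneqq1+(1-\chi_\delta)(\nu-1)+\mu_\delta
	\end{equation*}
	belongs to $\Vad$ (resp.\ $\mathcal V_c$), and $\nu_\delta\notin\mathcal C_j$ by Lemma~\ref{lemma inclusion}. As $\delta\to0$, we have $\nu_\delta\to\nu$ in $L^2(\Omega)$, and uniformly in case (ii).

	Consequently, $\sigma(\nu)=\emptyset$ is generic in both spaces. Lemma~\ref{lemma two phase} completes the proof of (i). The claim on the support in (ii) follows as in the proof of Theorem~\ref{theorem dense}.
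\end{proof}

\begin{remark}
	The proof modifies $\nu$ only near $x_0$. It therefore also applies to the closed set of all media in $\Vad$ that agree with a given one outside a fixed ball around $x_0$. Thus, a change in an arbitrarily small neighborhood of a single boundary point can remove the entire spectrum.
\end{remark}

\section{A Medium Whose Spectrum Fills the Plane}

In two dimensions, a conformal map turns \eqref{itp} into a comparison between two densities on a strip. We arrange these densities to be mirror images of each other. The problem then decouples according to parity, and one of the two parts turns out to have a positive index. The index is computed by moving an exponential weight across a root of the limit problem, an idea due to Kondrat'ev \cite{kondratiev67} (see also \cite{lockhart85}). We give the argument in full.

\subsection{An Index Computation}

A bounded operator between Hilbert spaces is \emph{upper semi-Fredholm} if it has a finite-dimensional kernel and a closed range. Equivalently, every weakly null sequence whose image tends to zero converges strongly. The index, which is the dimension of the kernel minus the codimension of the range, is constant along norm-continuous paths of such operators. It is also invariant under compact perturbations \cite[Theorems IV.5.17 and IV.5.26]{kato95}.

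Let $\Sigma\coloneqq\mathbb R\times(-1,1)$, with coordinates $(t,y)$. The subscripts $e$ and $o$ indicate even and odd functions of $y$, and $H^{-m}$ is the dual of $H^m_0$. We set
\begin{equation*}
	X\coloneqq L^2_e(\Sigma)\times H^2_{0,o}(\Sigma),\qquad Y\coloneqq H^{-2}_e(\Sigma)\times L^2_o(\Sigma).
\end{equation*}
For $0<\epsilon<\pi/2$, define
\begin{equation*}
	\kappa_0(y)\coloneqq\frac{\sin(\epsilon y)}{\epsilon},\qquad\gamma(s)\coloneqq\int_{-1}^1\kappa_0(y)\sin(sy)\dd y,\qquad\omega\coloneqq\frac{3\pi}2,\qquad S\coloneqq\omega+\epsilon.
\end{equation*}
Clearly, $\gamma>0$ on $(0,\pi]$. As $\epsilon\to0$, the function $\gamma$ converges uniformly on $\mathbb R$ to $\gamma_0(s)=2(\sin s-s\cos s)/s^2$. We have $\gamma_0(0)=0$, $\gamma_0(\omega)<0$, and
\begin{equation*}
	|\gamma_0(s)|\leq\frac{2\sqrt{1+\pi^2}}{\pi^2}<\frac8{\pi^2}=\gamma_0(\pi/2)\qquad\forall s\geq\pi.
\end{equation*}
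Hence, we can fix $\epsilon$ so small that
\begin{equation}\label{signs}
	\gamma(S)+\gamma(\epsilon)<0,\qquad\gamma(s)+\gamma(\pi/2)>0\quad\forall s\geq0.
\end{equation}

We call $\kappa\in C(\overline\Sigma)$ \emph{admissible} if it is real, odd in $y$, satisfies $y\kappa\geq cy^2$ for some $c>0$, and converges to $\kappa_0(y)$ uniformly in $y$ as $|t|\to\infty$. Fix $\varphi\in C^\infty(\mathbb R)$ with $\varphi(t)=|t|$ for $|t|\geq1$, and let $\Delta_p\coloneqq e^{-p\varphi}\Delta e^{p\varphi}$. For $p,q\in\mathbb R$ and admissible $\kappa$, we consider
\begin{equation*}
	\mathcal L_{p,q,\kappa}\colon X\to Y,\qquad(v,w)\mapsto(\Delta_pv,\ \Delta_{-q}w+\kappa v).
\end{equation*}
This operator depends norm-continuously on $p$, $q$, and $\kappa\in L^\infty(\Sigma)$.

\begin{lemma}\label{lemma fredholm}
	Let $\kappa$ be admissible. Suppose that either $p=q=0$, or
	\begin{equation*}
		q>0,\qquad|q-p|\leq\frac\pi2,\qquad\gamma(q+p)+\gamma(q-p)\neq0.
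	\end{equation*}
	Then $\mathcal L\coloneqq\mathcal L_{p,q,\kappa}$ is upper semi-Fredholm. Moreover, $\mathcal L_{0,0,\kappa_0}$ is invertible.
\end{lemma}

\begin{proof}
	\emph{Step 1.} We show for $x=(v,w)\in X$ that
	\begin{equation}\label{elliptic}
		\|x\|_X\leq CE,\qquad E\coloneqq\|\mathcal Lx\|_Y+\|v\|_{H^{-1}}+\|w\|_{H^1}.
	\end{equation}
	Since $\Delta_p-\Delta$ and $\Delta_{-q}-\Delta$ are of first order, we have $\|\Delta v\|_{H^{-2}}+\|\Delta w+\kappa v\|_{L^2}\leq CE$. In particular, $\|w\|_{H^2}\leq C(E+\|v\|_{L^2})$. The identity $\Delta(yw)=y\Delta w+2\partial_yw$ gives
	\begin{equation*}
		\int_\Sigma y\kappa|v|^2=\int_\Sigma y\overline v(\Delta w+\kappa v)-\int_\Sigma\overline v\,\Delta(yw)+2\int_\Sigma\overline v\,\partial_yw,
	\end{equation*}
	so that $\|yv\|_{L^2}^2\leq CE\|x\|_X$. Let $\chi\in C_0^\infty((-1,1))$ be a function of $y$ with $\chi=1$ on $[-\frac12,\frac12]$. Then
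	\begin{equation*}
		(1-\Delta)(\chi v)=\chi v-\chi\Delta v-2\partial_y(\chi'v)+\chi''v
	\end{equation*}
	is bounded by $CE$ in $H^{-2}(\mathbb R^2)$, whence $\|\chi v\|_{L^2}\leq CE$. Altogether, $\|x\|_X^2\leq C(E^2+E\|x\|_X)$, which proves \eqref{elliptic}.

	\emph{Step 2.} Let $\mathcal L^\pm$ be the operators obtained by replacing $\varphi$ with $\pm t$ and $\kappa$ with $\kappa_0$. They satisfy \eqref{elliptic} by the same proof. We claim that
	\begin{equation}\label{limit operators}
		\|x\|_X\leq C\|\mathcal L^\pm x\|_Y\qquad\forall x\in X.
	\end{equation}
	By the reflection $t\mapsto-t$, it suffices to treat $\mathcal L^+$. This operator commutes with the frequency projections in $t$, which are orthogonal in $X$ and in $Y$. If $x$ contains only frequencies $|\xi|\geq\Lambda\geq1$, then $\|v\|_{H^{-1}}+\|w\|_{H^1}\leq C\Lambda^{-1}\|x\|_X$. For large $\Lambda$, \eqref{limit operators} thus follows from \eqref{elliptic}.

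	For the frequencies $|\xi|\leq\Lambda$, consider the Fourier transformed operator
	\begin{equation}\label{fibre}
		(\hat v,\hat w)\mapsto(\hat v''+\alpha^2\hat v,\ \hat w''+\beta^2\hat w+\kappa_0\hat v),\qquad\alpha\coloneqq p+i\xi,\quad\beta\coloneqq q-i\xi,
	\end{equation}
	from $L^2_e\times H^2_{0,o}$ to $H^{-2}_e\times L^2_o$ on $(-1,1)$. The map $\hat v\mapsto\hat v''+\alpha^2\hat v$ is onto, and its kernel is spanned by $\cos(\alpha y)$. The map $\hat w\mapsto\hat w''+\beta^2\hat w$ is injective, and its range is the annihilator of $\sin(\beta y)/\beta$, to be read as $y$ if $\beta=0$. Therefore, \eqref{fibre} is bijective if and only if
	\begin{equation*}
		\mathfrak d(\xi)\coloneqq\int_{-1}^1\kappa_0(y)\cos(\alpha y)\frac{\sin(\beta y)}\beta\dd y\neq0.
	\end{equation*}
	The addition formula yields
	\begin{equation}\label{determinant}
		2\beta\,\mathfrak d(\xi)=\gamma(q+p)+\gamma(q-p-2i\xi).
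	\end{equation}
	The imaginary part of the right-hand side is $-\int_{-1}^1\kappa_0\cos((q-p)y)\sinh(2\xi y)\dd y$. It is nonzero for $\xi\neq0$, because $|q-p|\leq\pi/2$. Furthermore, $\mathfrak d(0)\neq0$ by hypothesis if $q>0$, while $\mathfrak d(0)=\int_{-1}^1y\kappa_0\dd y>0$ if $p=q=0$. By continuity, the inverses of \eqref{fibre} are uniformly bounded for $|\xi|\leq\Lambda$, and Plancherel's theorem gives \eqref{limit operators}.

	This argument also shows that the range of $\mathcal L^+$ contains the dense set of all elements with bounded frequency support. Hence, $\mathcal L^+$ is invertible. For $p=q=0$, it coincides with $\mathcal L_{0,0,\kappa_0}$.

	\emph{Step 3.} Let $x_j\rightharpoonup0$ in $X$ and $\mathcal Lx_j\to0$ in $Y$. Choose a smooth partition of unity $\chi_-+\chi_0+\chi_+=1$ in the variable $t$, where $\chi_0$ has compact support and $\chi_\pm$ is supported in $\{\pm t>T\}$. We take $T\geq1$ so large that $|\kappa-\kappa_0|\leq1/(2C)$ for $|t|>T$, with $C$ from \eqref{limit operators}. The commutators of $\mathcal L$ with these cutoffs are of first order, and their coefficients have compact support. They are thus compact from $X$ to $Y$. It follows that $\mathcal L(\chi_\pm x_j)\to0$ and $\mathcal L(\chi_0x_j)\to0$. Now \eqref{limit operators} gives $\chi_\pm x_j\to0$, whereas \eqref{elliptic} and Rellich's theorem give $\chi_0x_j\to0$. Hence, $x_j\to0$ in $X$.
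\end{proof}

\begin{lemma}\label{lemma index}
	Let $p_0\coloneqq\omega/2$ and $q_0\coloneqq\omega/2+\epsilon$. For every admissible $\kappa$, the operator $\mathcal L_{p_0,q_0,\kappa}$ is Fredholm with index at least one.
\end{lemma}

\begin{proof}
	We use the parameters $s=q+p$ and $d=q-p$, and write $\mathcal L[s,d]$ for $\mathcal L_{p,q,\kappa_0}$. The pair $(p_0,q_0)$ corresponds to $(s,d)=(S,\epsilon)$, for which Lemma~\ref{lemma fredholm} applies by \eqref{signs}. As the admissible functions form a convex set, it is enough to prove $\ind\mathcal L[S,\epsilon]\geq1$.

	Consider the path that runs along straight segments from $(0,0)$ to $(0,\pi/2)$ and then to $(S,\pi/2)$. Lemma~\ref{lemma fredholm} applies at each of its points, due to \eqref{signs} and $\gamma>0$ on $(0,\pi]$. Since $\mathcal L[0,0]$ is invertible, we obtain that
	\begin{equation}\label{index zero}
		\ind\mathcal L[S,\pi/2]=0.
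	\end{equation}
	From now on, $s=S$, so that $p=(S-d)/2$ and $q=(S+d)/2$. The operator $\mathcal L[S,d]$ is conjugate to
	\begin{equation*}
		\mathcal M(v,w)\coloneqq(\Delta v,\ \Delta w+e^{-S\varphi}\kappa_0v),
	\end{equation*}
	acting from $X_d\coloneqq e^{p\varphi}L^2_e\times e^{-q\varphi}H^2_{0,o}$ to $Y_d\coloneqq e^{p\varphi}H^{-2}_e\times e^{-q\varphi}L^2_o$. The expression $\mathcal M$ does not depend on $d$. Moreover, $X_{\pi/2}\subset X_\epsilon$, and $Y_{\pi/2}$ is dense in $Y_\epsilon$.

	By \eqref{signs}, there exists $d_*\in(\epsilon,\pi/2)$ with $\gamma(S)+\gamma(d_*)=0$. For the associated exponents $(p_*,q_*)$, \eqref{determinant} gives $\mathfrak d(0)=0$. Hence, there is an odd $\hat w\in H^2_0((-1,1))$ such that $(e^{p_*t}\cos(p_*y),\,e^{-q_*t}\hat w(y))$ is annihilated by $\mathcal M$ for $t>1$. Multiply this pair by a smooth function of $t$ that is $0$ for $t<1$ and $1$ for $t>2$, and call the result $x_*$. Since $\epsilon<d_*<\pi/2$ and $\mathcal Mx_*$ has compact support in $t$, we have that
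	\begin{equation}\label{extra element}
		x_*\in X_\epsilon\setminus X_{\pi/2},\qquad\mathcal Mx_*\in Y_{\pi/2}.
	\end{equation}

	Let $F$ be a finite-dimensional complement of $\mathcal MX_{\pi/2}$ in $Y_{\pi/2}$, and set $\widetilde{\mathcal M}(x,f)\coloneqq\mathcal Mx+f$. By \eqref{index zero}, $\widetilde{\mathcal M}$ maps $X_{\pi/2}\times F$ onto $Y_{\pi/2}$ with a kernel of dimension $\dim F$. On $X_\epsilon\times F$, its range is closed in $Y_\epsilon$ and contains $Y_{\pi/2}$, so it is all of $Y_\epsilon$. By \eqref{extra element}, we can write $\mathcal Mx_*=\mathcal Mx+f$ with $(x,f)\in X_{\pi/2}\times F$. Then $(x-x_*,f)$ is an element of the kernel that does not lie in $X_{\pi/2}\times F$. Thus, $\widetilde{\mathcal M}\colon X_\epsilon\times F\to Y_\epsilon$ has index at least $\dim F+1$, which means that $\ind\mathcal L[S,\epsilon]\geq1$.
\end{proof}

\subsection{Construction of the Medium}

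We identify $(t,y)$ with $\zeta=t+iy$. The function $\Phi_0(\zeta)\coloneqq\tanh(\omega\zeta/4)$ maps $\Sigma$ conformally onto the union $\Omega_0$ of the two discs with centers $\pm i$ and radius $\sqrt2$. This is a Lipschitz domain with two corners of opening $\omega$. Let
\begin{equation*}
	\Theta(\zeta)\coloneqq-i\tanh(\epsilon\zeta/2),\qquad\vartheta\coloneqq\Real\Theta=\frac{\sin(\epsilon y)}{\cosh(\epsilon t)+\cos(\epsilon y)}.
\end{equation*}
Note that $|\Theta|\leq1$ in $\Sigma$. For $b>0$, we define the holomorphic function $\Phi$ by
\begin{equation*}
	\Phi'=\Phi_0'e^{b\Theta},\qquad\Phi(0)=0.
\end{equation*}
The map $G\coloneqq\Phi\circ\Phi_0^{-1}$ satisfies $|G'-1|\leq e^b-1$. Any two points of $\Omega_0$ are joined in $\Omega_0$ by a path of length at most a fixed multiple of their distance. Hence, $G-\mathrm{id}$ is Lipschitz with constant $O(b)$, and it extends to the plane with a constant of the same order. For small $b$, the extension of $G$ is therefore a bi-Lipschitz homeomorphism of the plane, and it maps the finitely many Lipschitz graphs covering $\partial\Omega_0$ to Lipschitz graphs. Consequently, $\Phi$ is injective and $\Phi(\Sigma)$ is a bounded, simply connected Lipschitz domain. We set
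\begin{equation}\label{medium}
	\Omega\coloneqq\Phi(\Sigma),\qquad\nu\coloneqq e^{-4b\vartheta}\circ\Phi^{-1}.
\end{equation}
The function $\nu$ is real analytic in $\Omega$ and continuous on $\overline\Omega$, and $\|\nu-1\|_{C(\overline\Omega)}=O(b)$. The contrast vanishes only on the arc $\overline{\Phi(\mathbb R)}$ joining the two corners, and it has opposite signs on the two sides of this arc.

\begin{theorem}\label{theorem plane}
	For all sufficiently small $b>0$, the medium \eqref{medium} satisfies
	\begin{equation*}
		\sigma(\nu)=\mathbb C\setminus\{0\}.
	\end{equation*}
\end{theorem}

\begin{proof}
	Let $k\in\mathbb C\setminus\{0\}$ and $z\coloneqq k^2$. We introduce the even and odd functions
	\begin{equation*}
		\rho_e\coloneqq|\Phi_0'|^2\cosh(2b\vartheta),\qquad\rho_o\coloneqq|\Phi_0'|^2\sinh(2b\vartheta).
	\end{equation*}
	They satisfy
	\begin{equation}\label{densities}
		|\Phi'|^2=\rho_e+\rho_o,\qquad(\nu\circ\Phi)|\Phi'|^2=\rho_e-\rho_o.
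	\end{equation}
	A direct calculation gives $|\Phi_0'|^2=\frac{\omega^2}4\big(\cosh(\omega t/2)+\cos(\omega y/2)\big)^{-2}$. Hence, $|\Phi'|^2$ is bounded from above and below by positive multiples of $e^{-\omega|t|}$. Moreover, with $\tau\coloneqq4\omega^2b\epsilon$, the function $\kappa\coloneqq\tau^{-1}e^{S\varphi}\rho_o$ is admissible.

	Consider the system
	\begin{equation}\label{parity system}
		\left\{\begin{aligned}
			&\Delta v+z\rho_ev+z^2\tau\rho_ow=0&&\text{in }\Sigma\\
			&\Delta w+z\rho_ew+\tau^{-1}\rho_ov=0&&\text{in }\Sigma
		\end{aligned}\right.
	\end{equation}
	for $v=e^{p_0\varphi}\tilde v$ and $w=e^{-q_0\varphi}\tilde w$ with $(\tilde v,\tilde w)\in X$. Since $p_0+q_0=S$, it is equivalent to $(\mathcal L_{p_0,q_0,\kappa}+\mathcal K)(\tilde v,\tilde w)=0$, where
	\begin{equation*}
		\mathcal K(\tilde v,\tilde w)\coloneqq\big(z\rho_e\tilde v+z^2\tau\rho_oe^{-S\varphi}\tilde w,\ z\rho_e\tilde w\big).
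	\end{equation*}
	Multiplication by a bounded function that tends to zero as $|t|\to\infty$ is compact from $H^2_0(\Sigma)$ to $L^2(\Sigma)$ and, by duality, from $L^2(\Sigma)$ to $H^{-2}(\Sigma)$. Thus, $\mathcal K\colon X\to Y$ is compact. By Lemma~\ref{lemma index}, $\mathcal L_{p_0,q_0,\kappa}+\mathcal K$ has a positive index, so \eqref{parity system} has a nontrivial solution $(v,w)$.

	The functions $U\coloneqq v-z\tau w$ and $V\coloneqq v+z\tau w$ are not both zero. By \eqref{parity system},
	\begin{equation*}
		\Delta U+z(\rho_e-\rho_o)U=0,\qquad\Delta V+z(\rho_e+\rho_o)V=0.
	\end{equation*}
	In view of \eqref{densities}, the pair $(U\circ\Phi^{-1},V\circ\Phi^{-1})$ solves the two differential equations in \eqref{itp}. Both components belong to $L^2(\Omega)$, because $|\Phi'|^2\leq Ce^{-2p_0\varphi}$. Finally, $2q_0\geq\omega$ implies for every $f\in C_0^\infty(\Sigma)$ that
	\begin{equation*}
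		\|\Delta(f\circ\Phi^{-1})\|_{L^2(\Omega)}^2=\int_\Sigma|\Phi'|^{-2}|\Delta f|^2\leq C\|e^{q_0\varphi}f\|_{H^2(\Sigma)}^2.
	\end{equation*}
	By density, $w\circ\Phi^{-1}\in H^2_0(\Omega)$. As $U-V=-2z\tau w$, we conclude that $k\in\sigma(\nu)$.
\end{proof}

\begin{remark}
	For small $b$, the medium \eqref{medium} belongs to $\mathcal V_c$. By Theorem~\ref{theorem empty}(ii), an arbitrarily small uniform perturbation turns its spectrum from $\mathbb C\setminus\{0\}$ into the empty set.
\end{remark}

\begin{remark}
	Three related questions are not answered here. We do not know whether the spectrum can fill the plane if $N\geq3$ or if $\partial\Omega$ is smooth. We do not know whether Theorem~\ref{theorem empty}(ii) holds in $C^1(\overline\Omega)$. Finally, our results say nothing about the existence of real transmission eigenvalues when the contrast has a strict sign near $\partial\Omega$ and changes sign only in the interior.
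\end{remark}

\begin{thebibliography}{99}

\bibitem{ay24}
L.~Ammann and I.~Yousept.
\newblock Numerical analysis for a hyperbolic PDE-constrained optimization problem in acoustic full waveform inversion, 2024.
\newblock arXiv:2407.19273.

\bibitem{bps14}
E.~Bl{\aa}sten, L.~P\"aiv\"arinta, and J.~Sylvester.
\newblock Corners always scatter.
\newblock {\em Comm. Math. Phys.}, 331:725--753, 2014.

\bibitem{bc13}
A.-S. Bonnet-Ben~Dhia and L.~Chesnel.
\newblock Strongly oscillating singularities for the interior transmission eigenvalue problem.
\newblock {\em Inverse Problems}, 29:104004, 2013.

\bibitem{cch21}
F.~Cakoni, D.~Colton, and H.~Haddar.
\newblock Transmission eigenvalues.
\newblock {\em Notices Amer. Math. Soc.}, 68:1499--1510, 2021.

\bibitem{cch22}
F.~Cakoni, D.~Colton, and H.~Haddar.
\newblock {\em Inverse Scattering Theory and Transmission Eigenvalues}.
\newblock SIAM, second edition, 2022.

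\bibitem{cgh10}
F.~Cakoni, D.~Gintides, and H.~Haddar.
\newblock The existence of an infinite discrete set of transmission eigenvalues.
\newblock {\em SIAM J. Math. Anal.}, 42:237--255, 2010.

\bibitem{ch13}
F.~Cakoni and H.~Haddar.
\newblock Transmission eigenvalues in inverse scattering theory.
\newblock In {\em Inverse Problems and Applications: Inside Out II}. Cambridge University Press, 2013.

\bibitem{ckp89}
D.~Colton, A.~Kirsch, and L.~P\"aiv\"arinta.
\newblock Far-field patterns for acoustic waves in an inhomogeneous medium.
\newblock {\em SIAM J. Math. Anal.}, 20:1472--1483, 1989.

\bibitem{colton88}
D.~Colton and P.~Monk.
\newblock The inverse scattering problem for time-harmonic acoustic waves in an inhomogeneous medium.
\newblock {\em Quart. J. Mech. Appl. Math.}, 41:97--125, 1988.

\bibitem{cps07}
D.~Colton, L.~P\"aiv\"arinta, and J.~Sylvester.
\newblock The interior transmission problem.
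\newblock {\em Inverse Probl. Imaging}, 1:13--28, 2007.

\bibitem{gh12}
J.~Gell-Redman and A.~Hassell.
\newblock Potential scattering and the continuity of phase-shifts.
\newblock {\em Math. Res. Lett.}, 19:719--729, 2012.

\bibitem{hormander85}
L.~H\"ormander.
\newblock {\em The Analysis of Linear Partial Differential Operators III}.
\newblock Springer, 1985.

\bibitem{kato95}
T.~Kato.
\newblock {\em Perturbation Theory for Linear Operators}.
\newblock Springer, 1995.

\bibitem{kirsch86}
A.~Kirsch.
\newblock The denseness of the far field patterns for the transmission problem.
\newblock {\em IMA J. Appl. Math.}, 37:213--225, 1986.

\bibitem{kondratiev67}
V.~A. Kondrat'ev.
\newblock Boundary value problems for elliptic equations in domains with conical or angular points.
\newblock {\em Trudy Moskov. Mat. Obshch.}, 16:209--292, 1967.

\bibitem{lv12}
E.~Lakshtanov and B.~Vainberg.
\newblock Ellipticity in the interior transmission problem in anisotropic media.
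\newblock {\em SIAM J. Math. Anal.}, 44:1165--1174, 2012.

\bibitem{lv13}
E.~Lakshtanov and B.~Vainberg.
\newblock Applications of elliptic operator theory to the isotropic interior transmission eigenvalue problem.
\newblock {\em Inverse Problems}, 29:104003, 2013.

\bibitem{lockhart85}
R.~B. Lockhart and R.~C. McOwen.
\newblock Elliptic differential operators on noncompact manifolds.
\newblock {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 12:409--447, 1985.

\bibitem{nguyen17}
H.-M. Nguyen and Q.-H. Nguyen.
\newblock Discreteness of interior transmission eigenvalues revisited.
\newblock {\em Calc. Var. Partial Differential Equations}, 56:51, 2017.

\bibitem{ps08}
L.~P\"aiv\"arinta and J.~Sylvester.
\newblock Transmission eigenvalues.
\newblock {\em SIAM J. Math. Anal.}, 40:738--753, 2008.

\bibitem{robbiano13}
L.~Robbiano.
\newblock Spectral analysis of the interior transmission eigenvalue problem.
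\newblock {\em Inverse Problems}, 29:104001, 2013.

\bibitem{rynne91}
B.~P. Rynne and B.~D. Sleeman.
\newblock The interior transmission problem and inverse scattering from inhomogeneous media.
\newblock {\em SIAM J. Math. Anal.}, 22:1755--1762, 1991.

\bibitem{simon95}
B.~Simon.
\newblock Operators with singular continuous spectrum: I. General operators.
\newblock {\em Ann. of Math. (2)}, 141:131--145, 1995.

\bibitem{sylvester12}
J.~Sylvester.
\newblock Discreteness of transmission eigenvalues via upper triangular compact operators.
\newblock {\em SIAM J. Math. Anal.}, 44:341--354, 2012.

\end{thebibliography}

\end{document}
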